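\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Remark}{Remark}

\def\a{\alpha}\def\b{\beta}\def\d{\delta}\def\e{\epsilon}\def\g{\gamma}
\def\l{\lambda}\def\s{\sigma}\def\La{\Lambda}
\def\E{\mathbf{E}}\def\Pr{\mathbf{Pr}}\def\Q{\mathbf{Q}}\def\var{\mathbf{Var}}
\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}
\title{The cover time of an arbitrary digraph, to first order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cover time $C_D$ of the random walk on an arbitrary strongly connected
digraph $D$ with $n$ vertices. If $H_D$ is the maximum hitting time, then $C_D/H_D$ lies
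between $1$ and $1+\log n$.

We give a variational formula which is asymptotic to $C_D$ whenever this ratio grows faster
than $\log\log n$. Nothing is assumed about reversibility, mixing or degrees.

From the formula we obtain a deterministic polynomial time algorithm which finds the cover time
of every such digraph to within a factor $1+o(1)$. We also give a deterministic
quasi-polynomial time approximation scheme which applies to all digraphs.
\end{abstract}

\section{Introduction}
Let $D$ be a strongly connected digraph on a set $V$ of $n\ge3$ vertices. We allow loops and
positive edge weights, so the random walk on $D$ can be any irreducible finite Markov chain.
For $A\subseteq V$, let $\tau_A$ be the first time by which all of $A$ has been visited, and let
$C(A)=\max_x\E_x\tau_A$. The {\em cover time} is $C_D=C(V)$. Let $H(x,y)$ be the expected time
to reach $y$ from $x$, and let $H_D=\max_{x,y}H(x,y)$. Matthews \cite{Mat} proved that
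\begin{equation}\label{mat}
\E_x\tau_A\le(1+\log|A|)\max_{u,v\in A}H(u,v)\qquad\text{for }x\in A,
\end{equation}
and so $H_D\le C_D\le(1+\log n)H_D$.

Hitting times are found by solving linear equations, whereas computing the cover time exactly is
\#P-hard \cite{Agh}. Aldous and Fill \cite{AF} asked how well it can be approximated
deterministically. For undirected graphs the main general results are the following.
\begin{itemize}
\item Kahn, Kim, Lov\'asz and Vu \cite{KKLV} gave an $O((\log\log n)^2)$-approximation.
\item Ding, Lee and Peres \cite{DLP} showed that the cover time is within a constant factor of
the number of edges times the square of the expected maximum of the Gaussian free field.
\item Ding \cite{Ding}, for bounded degree, and Zhai \cite{Zhai}, in general, showed that this
expression is asymptotic to $C_D$ when $C_D/H_D\to\infty$.
\item Meka \cite{Meka} gave a deterministic approximation scheme for the expected maximum, and hence
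for the cover time in that range.
\end{itemize}

The Gaussian description depends on reversibility. Upper bounds of a similar kind hold for digraphs
\cite{Lehec,DA}, but Lehec \cite{Lehec} points out that the chaining bound is too large by a factor
$\log n$ for the directed cycle. Accurate results have been obtained model by model.
Cooper and Frieze \cite{CF} proved that if $np=d\log n$ with $d>1$, then with high probability
the random digraph $D_{n,p}$ has cover time asymptotic to $d\log(d/(d-1))\,n\log n$. Their method
needs rapid mixing and a close estimate of the stationary distribution.
Sparse directed configuration models are treated by Caputo and Quattropani \cite{CQ} and by
Cai and Perarnau \cite{CP}. We know of no general result for digraphs which gives the leading constant.

Throughout the paper logarithms are natural, and the constants implied by $O(\cdot)$ and $\Omega(\cdot)$
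are absolute. In statements about algorithms the transition probabilities are rational. We write
$$h_D=H_D\log\log n.$$

\begin{theorem}\label{thalg}
There is a deterministic polynomial time algorithm which, given any strongly connected digraph $D$,
computes a number $\wh C$ such that
$$C_D\le\wh C\le C_D+O\left(C_D^{10/11}h_D^{1/11}+h_D\right).$$
In particular, $\wh C=(1+o(1))C_D$ for every sequence of digraphs with $C_D/h_D\to\infty$.
\end{theorem}

The algorithm evaluates a formula, and most of our work goes into proving this formula.
Let $\e_0>0$ be a sufficiently small absolute constant. Call $\e$ {\em admissible} if $1/\e$ is an
integer and $(\log n)^{-1/10}\le\e\le\e_0$. Given a non-empty $U\subseteq V$, we watch the walk only
while it is in $U$, using a clock which makes the stationary distribution uniform
(Section \ref{remove}). Each $v\in U$ then receives a value
$$t(v)=\min_\a\frac{S(\a)}{\La_v(\a)},$$
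defined in \eqref{rec}--\eqref{tv}. Here $\a$ is a vector of $O(\e^{-1}\log\log n)$ exponents,
$S$ is an explicit polynomial, and $\La_v$ is obtained from the resolvent of the walk by one matrix
inversion per exponent. Let $\Theta_\e(U)$ be $2H_D$ times the median of $(t(v):v\in U)$.

\begin{theorem}\label{thform}
For every strongly connected digraph $D$ and every admissible $\e$,
$$C_D=(1+O(\e))\max_{U\subseteq V}\Theta_\e(U)+O(\e^{-10}h_D).$$
\end{theorem}

A separate and much shorter argument covers all digraphs, at a cost in running time.

\begin{theorem}\label{thq}
There is a deterministic algorithm which, given $D$ and a rational $0<\e<1$, computes $C_D$ to within a factor
$1\pm\e$. Its running time is $\exp\{(\log(n/\e))^{O(1)}\}$ times a polynomial in the input length.
\end{theorem}

\begin{Remark}
The digraphs of \cite{CF}, for constant $d>1$, have $C_D/H_D$ of order $\log n$, the top of the possible
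range. Theorems \ref{thalg} and \ref{thform} give the leading constant for all digraphs until this ratio
falls to order $\log\log n$. We do not obtain a polynomial time approximation scheme when $C_D=O(h_D)$.
In that range the leading constant is given only by Theorem \ref{thq}.
\end{Remark}

\section{Outline of the paper}
The formula comes from the following picture. Scale time so that hitting times are at most 1,
and suppose that an observer records the position of the walk at rate $\l$. To leave a vertex $v$
unvisited, the walk must behave atypically, and part of this behaviour shows in the record.
It turns out that at rate $\l$ there are only about $\l$ essentially different vertices. So the
visible part of the atypical behaviour can have probability no smaller than about $1/\l$.
Roughly, $t(v)$ is the longest time for which $v$ can be avoided subject to this constraint at every
rate $\l$. The exponents $\a$ are the Lagrange multipliers.

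For the upper bound we must justify the count of different vertices. An entropy inequality shows that
the rows and columns of the resolvent change slowly along the walk. We deduce that the effect of all
finer scales near $v$ is described by one vertex from a small net and one real number.
For the lower bound we tilt the walk so that it avoids $v$, and average the truncated likelihood ratios
over $v$. A short piece of the walk affects few vertices, so the average has a small second moment.

Several ingredients have well known ancestors. Nested entropy constraints and iterated fractional moments
come from the generalized random energy model \cite{Der,Rue}. Multi-scale second moment arguments for cover
times appear in \cite{DPRZ}, and chaining over nets in \cite{KKLV,Lehec}. The use of entropy to
compare transition probabilities from nearby points is adapted from \cite{BDKY}.

Section \ref{mainlem} proves a concentration inequality. Section \ref{structure} defines $t(v)$ and
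constructs the nets, and Section \ref{cover} proves the upper and lower bounds. These two sections
use a normalization which we call {\bf Assumption 1}. It is removed in Section \ref{remove}, where
Theorem \ref{thform} is proved. Section \ref{algs} proves Theorems \ref{thalg} and \ref{thq}.

We use the following occupation identity \cite[Chapter 2, Proposition 3]{AF}. Let $\pi$ be the stationary
distribution of the chain $(X_t)$. If $X_0=x$ and $\tau$ is a (possibly randomized) stopping time of finite mean with
$X_\tau=x$, then
\begin{equation}\label{occ}
\E_x(\text{time spent at $y$ before }\tau)=\pi_y\,\E_x\tau.
\end{equation}

\section{Main Lemma}\label{mainlem}
Aldous \cite{Al91} proved that $\tau_V$ is concentrated when $C_D/H_D\to\infty$, and Zhai \cite{Zhai}
obtained exponential tails for reversible chains. We need such tails without reversibility.
As in \cite{Al16}, we use the martingale given by the expected remaining time.

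\begin{lemma}\label{conc}
There is an absolute constant $\kappa$ with the following property. Consider an irreducible finite chain, in
discrete or continuous time, with all hitting times at most $H$. For every state $x$, set $A$, $0<\e\le1$ and $a\ge1$,
$$\Pr_x\left(|\tau_A-\E_x\tau_A|>\e\,\E_x\tau_A+\kappa aH/\e\right)\le2e^{-a}.$$
\end{lemma}
\begin{proof}
In discrete time we may round $H$ up to an integer. Write $\tau=\tau_A$ and $f(x,B)=\E_x\tau_B$.
The function $C(\cdot)$ is increasing, and
$$C(B)-H\le f(x,B)\le C(B),\qquad C(B)\le C(B\setminus\{v\})+H.$$
Let $A_t$ be the part of $A$ not visited during $[0,t]$. Then $M_t=\min(t,\tau)+f(X_t,A_t)$ is a martingale.
The process $F_t=C(A_0)-C(A_t)$ is non-decreasing and its jumps are at most $H$.
Whatever the pair $(X_0,A_0)$,
$$\E F_H\le C(A_0)-\E f(X_H,A_H)\le C(A_0)-f(X_0,A_0)+H\le2H,$$
so $\Pr(F_H\ge4H)\le1/2$. Apply this again each time $F$ first reaches a multiple of $5H$. The overshoot is at most
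$H$, and so $\Pr(F_H\ge5iH)\le2^{-i}$ for all $i$.

Now $M_H-M_0$ has mean zero and absolute value at most $2H+F_H$. Hence, for an absolute constant $\kappa_0$,
$\E e^{\theta(M_H-M_0)}\le e^{\kappa_0\theta^2H^2}$ whenever $|\theta|\le1/(\kappa_0H)$.
As $M$ is constant after time $\tau$, the sequence
$\exp\{\theta M_{iH}-\kappa_0\theta^2H^2\min(i,\lceil\tau/H\rceil)\}$ is a supermartingale. By Fatou's lemma,
$$\E\exp\{\theta(\tau-\E\tau)-\kappa_0\theta^2H(\tau+H)\}\le1.$$
Take $\theta=\pm\e/(2\kappa_0H)$. With probability at least $1-2e^{-a}$ we get
$|\tau-\E\tau|\le\frac\e2(\tau+H)+2\kappa_0aH/\e$. Substituting $\tau\le\E\tau+|\tau-\E\tau|$ gives the lemma.
\end{proof}

\section{Structural properties of the walk}\label{structure}
\subsection{Scales and segments}
In Sections \ref{structure} and \ref{cover}, $\e$ is admissible (so $n$ is large), and we assume the following.

\medskip\noindent
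{\bf Assumption 1:} The walk is an irreducible continuous time chain on a set $U$ of $N\le n$ vertices.
Its stationary distribution is uniform, and $H(x,y)\le1$ for all $x,y$.
\medskip

Let $\ell=\lceil\log\log n\rceil$, $\d=\e^3$ and $L=2\ell/\e$. Let $\l_0=\e$ and $\l_1=2^{\ell/\e^7}$.
For $j\ge1$ let $\l_{j+1}$ be the least power of 2 which is at least $\l_j^{1+\e}$, and put
$$s_j=\log\l_j,\qquad\g_j=\l_j^{-3\d},\qquad\eta_j=\l_j^{-\e/3}.$$
For $j\ge0$ put $\rho_j=\l_j/\l_{j+1}$. The following bounds, for $j\ge1$, will be used repeatedly:
\begin{equation}\label{par}
\l_j^{1+\e}\le\l_{j+1}\le\l_j^{1+2\e},\qquad\prod_{i=1}^j\g_i^{-1}\le\l_j^{4\e^2},\qquad
\l_j^\d\ge(\log n)^{100},\qquad2L\le\log n.
\end{equation}

A {\em block} is generated as follows. Start the walk at a uniform random vertex. Independently, take nested
Poisson processes of {\em marks}, the marks of level $j$ having rate $\l_j$. Stop at the first mark of level 0.
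The marks of level $j$ cut the block into {\em $j$-segments}. Each $j$-segment consists of a geometric number,
with mean $1/\rho_j$, of $(j+1)$-segments, called its {\em children}. The {\em type} of a segment is the pair $(x,y)$
formed by its first and last vertices. For a function $f$ on $U^2$, $f(\s)$ means the value of $f$ at the type of $\s$.
Given the nesting and the types of all segments of level at most $j$, the $j$-segments are independent, and the law of each
depends only on its type.

Let $\cL$ be the generator. The transition matrix across a $j$-segment is $K_j=\l_j(\l_jI-\cL)^{-1}$. These
matrices are positive and doubly stochastic, they commute, and
\begin{equation}\label{res}
K_j=\rho_jK_{j+1}+(1-\rho_j)K_{j+1}K_j.
\end{equation}
Let $\mu_j=\l_jK_j/N$ and $\|f\|_j=\sum_{x,y}\mu_j(x,y)|f(x,y)|$. The expected sum of $|f|$ over the $j$-segments
of a block is $\|f\|_j/\e$.

For $\Psi:U^2\to[0,1]$, let $\cR_j\Psi(x,y)$ be the expected product of $\Psi$ over the children of a $j$-segment of
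type $(x,y)$. Explicitly, with $B(x,y)=K_{j+1}(x,y)\Psi(x,y)$,
\begin{equation}\label{Rj}
\cR_j\Psi(x,y)=\frac{[\rho_jB(I-(1-\rho_j)B)^{-1}](x,y)}{K_j(x,y)}.
\end{equation}
The map $\cR_j$ is increasing. Since $|\prod x_i-\prod y_i|\le\sum|x_i-y_i|$ for numbers in $[0,1]$,
\begin{equation}\label{lip}
\|\cR_j\Psi-\cR_j\Psi'\|_j\le\|\Psi-\Psi'\|_{j+1}.
\end{equation}

Let $p^v_j(x,y)$ be the probability that a $j$-segment of type $(x,y)$ visits $v$. Thus $\cR_j(1-p^v_{j+1})=1-p_j^v$.
A $j$-segment started at $x$ visits $v$ with probability $K_j(x,v)/K_j(v,v)$. It follows that
\begin{equation}\label{cap}
\mu_j(x,y)p_j^v(x,y)=c_j(v)K_j(x,v)K_j(v,y),\quad\text{where }c_j(v)=\|p_j^v\|_j=\frac{\l_j}{NK_j(v,v)}.
\end{equation}
Start the walk at $v$, and apply \eqref{occ} to the first time it is at $v$ at or after the first mark of level $j$. This gives
\begin{equation}\label{kac}
\frac1{c_j(v)}=\frac1{\l_j}+\sum_yK_j(v,y)H(y,v).
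\end{equation}
In particular $c_0(v)\ge\e/2$. For $j\ge1$ we get $c_j(v)\ge1/2$, and so
\begin{equation}\label{flat}
K_j(x,v)\le K_j(v,v)\le2\l_j/N.
\end{equation}

\subsection{The formula}\label{formula}
Let $J=J(v)\ge0$ be the largest integer such that $c_j(v)\le\l_j^\d$ for all $1\le j\le J$.
Since $c_j(v)\ge\l_j/N$, we have $\l_{J+1}\le n^2$ if $J\ge1$, and $J+2\le L$ in all cases.

If $J=0$ put $t(v)=0$. Otherwise let $\Gamma_j(z)=\g_j+(1-\g_j)z$. For $\a\in[0,1]^J$ define
\begin{equation}\label{rec}
\Phi_J=1-p_J^v,\qquad\Psi_j=\Gamma_j(\Phi_j)^{\a_j},\qquad\Phi_{j-1}=\cR_{j-1}\Psi_j\qquad(j=J,\ldots,1),
\end{equation}
where the middle equation is read entry by entry. With $\b_j=\a_1\cdots\a_j$ and $\b_0=1$, let
\begin{equation}\label{tv}
\La_v(\a)=\|1-\Phi_0\|_0,\qquad S(\a)=s_1+\sum_{j=1}^J\b_j(s_{j+1}-s_j),\qquad
t(v)=\min_{\a}\frac{S(\a)}{\La_v(\a)}.
\end{equation}
The ratio is infinite if some $\a_j=0$, since then $\La_v=0$. By downward induction,
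\begin{equation}\label{dom}
1-p_j^v\le\Phi_j\le\Psi_j\le1.
\end{equation}
The maps $z\mapsto\Gamma_j(z)^{\a_j}$ and $z\mapsto\log\Gamma_j(z)$ have Lipschitz constant at most $1/\g_j$ on $[0,1]$.

To interpret $\Gamma_j$, declare each $j$-segment, $1\le j\le J$, to be {\em excused}, independently with probability $\g_j$.
A segment is {\em live} if none of its proper ancestors is excused.

Let $q=\lceil\log n\rceil^2$. Call $\a$ a {\em grid point} if its entries are multiples of $1/q$.

\begin{lemma}\label{grid}
We have $t(v)\le\log^2n$. If $J(v)\ge1$, then some grid point satisfies $S(\a)\le(1+\e)t(v)\La_v(\a)$.
\end{lemma}
\begin{proof}
When all $\a_j=1$, $1-\Phi_0$ is the probability, given the type of a block, that one of its live unexcused $J$-segments
visits $v$. So $\La_v\ge c_0(v)\prod_j(1-\g_j)\ge\e/4$, while $S=s_{J+1}\le2\log n$. This proves the first claim.
For the second, round a minimizer up to the grid. This does not decrease $\La_v$, and it increases $S$ by at most
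$Ls_{J+1}/q\le1\le\e s_1$.
\end{proof}

\subsection{Properties needed for the upper bound}
Define the distance
$$\Delta_j(u,v)=\|K_j(u,\cdot)-K_j(v,\cdot)\|_{\ell^1}+\|K_j(\cdot,u)-K_j(\cdot,v)\|_{\ell^1}.$$
Call $v$ {\em good} if
\begin{equation}\label{good}
\sum_b\big(K_{j+1}(v,b)+K_{j+1}(b,v)\big)\Delta_j(v,b)\le\eta_j\qquad\text{for all }1\le j\le L.
\end{equation}

\begin{lemma}\label{lemgood}
At least $3N/4$ vertices are good.
\end{lemma}
\begin{proof}
Fix $j$ and write $K=K_j$, $K'=K_{j+1}$, $\rho=\rho_j$. Let $\mathrm{Ent}(\cdot)$ denote the average entropy of the rows of a
stochastic matrix. By \eqref{res} and concavity, $\mathrm{Ent}(K)\ge(1-\rho)\mathrm{Ent}(K'K)$. As $K'$ is doubly stochastic,
$$\frac1N\sum_{v,b}K'(v,b)\,\mathrm{KL}\big(K(b,\cdot)\,\|\,K'K(v,\cdot)\big)=\mathrm{Ent}(K'K)-\mathrm{Ent}(K)\le\rho\log N,$$
where $\mathrm{KL}$ is relative entropy. Also $\|K'K(v,\cdot)-K(v,\cdot)\|_{\ell^1}\le2\rho$ by \eqref{res}. Pinsker's
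inequality and Jensen's inequality now give
$$\frac1N\sum_{v,b}K'(v,b)\|K(b,\cdot)-K(v,\cdot)\|_{\ell^1}\le\sqrt{2\rho\log N}+2\rho.$$
The same argument applies to the transposed matrices. Since $\rho\le\l_j^{-\e}$, the left side of \eqref{good} has average
at most $\l_j^{-\e/2}\log n$. The proportion of vertices which are not good is thus at most $L\l_1^{-\e/6}\log n\le1/4$.
\end{proof}

\begin{lemma}\label{net}
Let $A$ be a set of good vertices and let $1\le j\le L$. There is a set $\cN_j\subseteq A$ with $|\cN_j|\le4\l_{j+1}$, and a map
$w_j:A\to\cN_j$ fixing $\cN_j$, such that for all $v\in A$,
$$\Delta_j(v,w_j(v))\le4\eta_j\qquad\text{and}\qquad c_j(w_j(v))\ge c_j(v).$$
\end{lemma}
\begin{proof}
Examine the vertices of $A$ in decreasing order of $c_j$. If $v$ is within distance $4\eta_j$ of a vertex already in $\cN_j$,
map it to that vertex. Otherwise add it to $\cN_j$. The balls in $U$ of radius $2\eta_j$ about the vertices $w\in\cN_j$ are disjoint.
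By \eqref{good}, the ball about $w$ has mass at least $1/2$ under $K_{j+1}(w,\cdot)$. By \eqref{flat} it has at least
$N/(4\l_{j+1})$ vertices.
\end{proof}

The next lemma says that one application of $\cR_j$ erases the detail of any function satisfying \eqref{dom}.

\begin{lemma}\label{round}
Let $A$ be a set of good vertices with a common value of $J$, and let $w_j$ be as in Lemma \ref{net}. Let $u\in A$ and $1\le j\le J$.
Suppose that either $\Phi=1-p_j^u$, or $j<J$ and $\Phi=\cR_j\Psi$ with $1-p_{j+1}^u\le\Psi\le1$. Then there is a multiple
$a\in[0,1]$ of $\l_j^{-\e}$ such that
$$\big\|\Phi-\big(1-a\,p_j^{w_j(u)}\big)\big\|_j\le\l_j^{-\e/4}.$$
\end{lemma}
\begin{proof}
Let $\nu(x,y)=\mu_j(x,y)(1-\Phi(x,y))$, with marginals $\nu_1,\nu_2$ and total mass $|\nu|$. Since $\Phi\ge1-p_j^u$, we have
$|\nu|\le c_j(u)$. Put $\zeta=\l_{j+1}^\d(\eta_j+2\rho_j)$. We claim that
\begin{equation}\label{rank}
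\sum_{x,y}\big|\nu(x,y)-|\nu|K_j(x,u)K_j(u,y)\big|\le2\zeta.
\end{equation}
If $\Phi=1-p_j^u$ the left side is zero, by \eqref{cap}. In the other case, take a $j$-segment with uniform start, and call each child
$\s$ {\em trapped}, independently with probability $1-\Psi(\s)$. Then $\nu(x,y)/\l_j$ is the probability that the segment has type $(x,y)$ and
has a trapped child. Let $\chi(x,b)/\l_j$ be the probability that it starts at $x$ and its first trapped child ends at $b$.
By the Markov property,
$$\nu(x,y)=\sum_b\chi(x,b)\big(\rho_j1_{b=y}+(1-\rho_j)K_j(b,y)\big).$$
Counting all trapped children instead of just the first, and using \eqref{cap},
$$\sum_x\chi(x,b)\le\sum_z\mu_{j+1}(z,b)p^u_{j+1}(z,b)=c_{j+1}(u)K_{j+1}(u,b)\le\l_{j+1}^\d K_{j+1}(u,b).$$
So \eqref{good} gives $\sum_{x,y}|\nu(x,y)-\nu_1(x)K_j(u,y)|\le\zeta$.

Read backwards, the endpoints of the children form a stationary chain whose matrix is the transpose of $K_{j+1}$. The same argument,
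applied to the last trapped child, therefore gives $\sum_{x,y}|\nu(x,y)-K_j(x,u)\nu_2(y)|\le\zeta$. Summing over $y$ inside the modulus,
$\sum_x|\nu_1(x)-|\nu|K_j(x,u)|\le\zeta$. This proves \eqref{rank}.

Let $w=w_j(u)$. Replacing $u$ by $w$ in \eqref{rank} adds at most $4\eta_j|\nu|$ to the error. Let $a$ be $|\nu|/c_j(w)\le1$,
rounded down to a multiple of $\l_j^{-\e}$. By \eqref{cap}, the norm in the lemma is at most
$2\zeta+(4\eta_j+\l_j^{-\e})\l_j^\d\le11\l_j^{2\d-\e/3}\le\l_j^{-\e/4}$.
\end{proof}

\section{The cover time under Assumption 1}\label{cover}
\subsection{Independent blocks}
Let $\Pi(T)$ consist of a Poisson number, with mean $\e T$, of independent blocks. Their expected total length is $T$.

\begin{lemma}\label{link}\
\begin{description}
\item[(a)] If $\Pi(T)$ covers $A$ with probability at least $1-\e$, then $C(A)\le(1+O(\e))T$.
\item[(b)] If $\Pi(T)$ fails to cover $U$ with probability at least $\l_1^{-4}$, then
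$$C(U)\ge(1-O(\e))T-O(\e^{-10}\ell).$$
\end{description}
\end{lemma}
\begin{proof}
(a) A single walk can generate the blocks in turn, by waiting before each block until it hits the required starting vertex.
The expected time used is at most $T+\e T$. Hence $C(A)\le(1+\e)T+\e C(A)$.

(b) Regard $\Pi(T)$ as an initial part of an infinite sequence of blocks, and build a walk from this sequence.
If the walk built so far ends at $z$ and the next block visits $z$, append the part of that block after its first visit to $z$.
Given the past, a block is used with probability $\E e^{-\e\tau_{\{z\}}}\ge1-\e$. The appended pieces have independent exponential
lengths of mean $1/\e$, and together they form a trajectory of the chain.

Apply Chernoff bounds to the number of blocks, the number used, and the sum of the lengths. They show that $\Pi(T)$ supplies
length at least $(1-4\e)T$, except with probability $3e^{-\Omega(\e^3T)}$. So
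$$\l_1^{-4}\le3e^{-\Omega(\e^3T)}+\Pr(\tau_U>(1-4\e)T).$$
If the first term is the larger, then $T=O(\e^{-3}s_1)=O(\e^{-10}\ell)$. Otherwise Lemma \ref{conc} gives
$(1-4\e)T\le(1+\e)C(U)+O(s_1/\e)$.
\end{proof}

Once $J$ is fixed we use the following filtration on $\Pi(T)$. The $\s$-field $\cF_0$ is trivial. For $1\le j\le J$, $\cF_j$ records
the nesting and the types of the segments of level at most $j$, and which segments of level less than $j$ are excused.
Finally, $\cF_{J+1}$ records everything.

\subsection{Upper bound on the cover time}
\begin{lemma}\label{upper}
If every $v\in A$ is good and has $t(v)\le T$, then
$$C(A)\le(1+O(\e))T+O(\e^{-10}\ell).$$
\end{lemma}
\begin{proof}
By Lemma \ref{grid} we may assume $\e^{-10}\ell\le T\le\log^2n$. Let $T_1=(1+9\e)T$ and $T_2=T_1/(1-\e)$.
We show that if $J(v)=J$ is constant on $A$, then
\begin{equation}\label{goal}
\Pr(\Pi(T_2)\text{ does not cover }A)\le\l_1^{-\e/40}.
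\end{equation}
There are at most $L$ values of $J$, and $L\l_1^{-\e/40}\le\e$, so the lemma then follows from Lemma \ref{link}(a).
Take the nets $\cN_1,\ldots,\cN_{J+1}$ for $A$ from Lemma \ref{net}.

\medskip\noindent{\bf Rounding the recursion.}
Fix $w\in\cN_{J+1}$. If $J\ge1$, choose a grid point $\a=\a(w)$ with
\begin{equation}\label{choice}
S(\a)\le(1+\e)T\La_w(\a).
\end{equation}
Put $u_{J+1}=w$ and $\Phi'_J=1-p_J^w$. For $j=J,\ldots,1$ define
$$u_j=w_j(u_{j+1}),\qquad\wh\Phi_j=1-a_jp_j^{u_j},\qquad\Phi'_{j-1}=\cR_{j-1}\big(\Gamma_j(\wh\Phi_j)^{\a_j}\big).$$
Here $a_j$ is the least multiple of $\l_j^{-\e}$ in $[0,1]$ for which
\begin{equation}\label{err}
\|\Phi'_j-\wh\Phi_j\|_j\le\l_j^{-\e/4}.
\end{equation}
It exists by Lemma \ref{round} with $u=u_{j+1}$. Let $\La'=\|1-\Phi'_0\|_0$, and let $d_j=\|\Phi'_j-\Phi_j\|_j$, where $\Phi_j$
is given by \eqref{rec} for $w$. Then $d_J=0$, and $d_{j-1}\le(d_j+\l_j^{-\e/4})/\g_j$ by \eqref{lip}. So by \eqref{par},
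\begin{equation}\label{Lerr}
|\La'-\La_w(\a)|\le\sum_{j=1}^J\l_j^{4\e^2-\e/4}\le1/T_1.
\end{equation}

For $j\le J$, the {\em $j$-label} of $w$ is $(u_j,a_j,\a_1,\ldots,\a_j)$. Its $(J+1)$-label is $w$ itself.
The $(j+1)$-label determines $\Phi'_j$ and the $j$-label. Since $s_j\ge\e js_1$, we have $(q+1)^j\le e^{3j\ell}\le\l_j^{\e/2}$.
So for $1\le j\le J+1$ the number of $j$-labels is at most
\begin{equation}\label{labels}
4\l_{j+1}(\l_j^\e+1)(q+1)^j\le\l_j^{1+4\e}.
\end{equation}

\medskip\noindent{\bf Exceptional blocks.}
The {\em cell} of $w$ is $\{v\in A:w_{J+1}(v)=w\}$. A block is {\em exceptional for $w$} if
\begin{description}
\item[(i)] it visits $w$ but does not visit the whole cell of $w$, or
\item[(ii)] for some $1\le j\le J$, the sum of $|\Phi'_j-\wh\Phi_j|$ over its $j$-segments exceeds $\l_j^{-\e/8}$.
\end{description}
Let $u,v$ lie in the same cell. By \eqref{kac} and the maximality of $J$,
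$$H(u,v)\le\frac1{\l_{J+1}}+\sum_yK_{J+1}(u,y)H(y,v)\le\frac1{c_{J+1}(v)}+\Delta_{J+1}(u,v)\le2\l_{J+1}^{-\d}.$$
Blocks end at rate $\e$. So by \eqref{mat}, a block satisfies (i) with probability at most $2\e\l_{J+1}^{-\d}(1+\log n)$.
The number of such blocks in $\Pi(T_2)$ is therefore Poisson with mean at most $\l_{J+1}^{-\d/2}$.
By \eqref{err} and Markov's inequality, the number satisfying (ii) for a given $j$ is Poisson with mean at most
$T_2\l_j^{-\e/8}\le\l_{j+1}^{-\d/2}$.

Each of these counts depends on $w$ only through an $i$-label, where $i=J+1$ or $i=j+1$ respectively. It reaches $6/\d$ with
probability at most $(\l_i^{-\d/2})^{6/\d}=\l_i^{-3}$. By \eqref{labels}, except with probability $L/\l_1$, every $w$ has at most
$6L/\d$ exceptional blocks.

Let $\cE$ be the event that, for some $w\in\cN_{J+1}$, no block of $\Pi(T_1)$ visits $w$ or is exceptional for $w$.
Obtain $\Pi(T_1)$ from $\Pi(T_2)$ by deleting blocks independently with probability $\e$. If $\Pi(T_2)$ misses $v\in A$, then every
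block which visits $w=w_{J+1}(v)$ is exceptional for $w$. If all blocks exceptional for $w$ are deleted, then $\cE$ occurs. Thus
$$\Pr(\Pi(T_2)\text{ does not cover }A)\le L/\l_1+\e^{-6L/\d}\,\Pr(\cE).$$
Now $6L/\d=12\ell\e^{-4}$, while $\e s_1=\ell\e^{-6}\log2$. So \eqref{goal} will follow from
\begin{equation}\label{goal2}
\Pr(\cE)\le\l_1^{-\e/30}.
\end{equation}

\medskip\noindent{\bf Proof of \eqref{goal2}.}
If $J=0$, each $w$ is missed with probability $e^{-T_1c_0(w)}\le e^{-\e T_1/2}\le\l_1^{-3}$, and \eqref{labels} gives the result.
Let $J\ge1$. For a given $w$, put $Z'_0=T_1\La'$ and
$$Z'_j=-\sum_\s\log\Gamma_j(\Phi'_j(\s)),\qquad\wh Z_j=-\sum_\s\log\Gamma_j(\wh\Phi_j(\s))\qquad(1\le j\le J),$$
the sums being over all $j$-segments of $\Pi(T_1)$. Let $\wh M_0=1$ and
$$\wh M_{j+1}=\wh M_je^{Z'_j-\a_{j+1}\wh Z_{j+1}}\quad(0\le j<J),\qquad\wh M_{J+1}=\wh M_Je^{Z'_J}1_{\{w\text{ is missed}\}}.$$
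The number of blocks is Poisson, so $\E e^{-\a_1\wh Z_1}=e^{-T_1\La'}$. For $j\ge1$,
$$\E(\wh M_{j+1}/\wh M_j\mid\cF_j)=e^{Z'_j}\prod_\s\Phi'_j(\s)\le1.$$
Hence $\E\wh M_j\le1$. Moreover, $\wh M_j$ depends on $w$ only through its $j$-label. By Markov's inequality and \eqref{labels},
the following hold except with probability $L\l_1^{-\e}+\e T_1\l_1^{-\e/20}\le\l_1^{-\e/30}$: there are at most $\l_1^{\e/20}$
blocks, and
$$y_j:=\log\wh M_j\le(1+5\e)s_j\qquad\text{for all $w$ and all }1\le j\le J+1.$$

Suppose that they hold, and that some $w$ witnesses $\cE$. Put $\b_{J+1}=0$. Since $\b_j\a_{j+1}=\b_{j+1}$, summation by parts gives
$$T_1\La'+\sum_{j=1}^J\b_j(Z'_j-\wh Z_j)=\sum_{j=0}^J\b_j(y_{j+1}-y_j)=\sum_{j=1}^{J+1}(\b_{j-1}-\b_j)y_j\le(1+5\e)S(\a).$$
No block is exceptional for $w$, so $\sum_j|Z'_j-\wh Z_j|\le\l_1^{\e/20}\sum_j\l_j^{3\d-\e/8}\le1$. By \eqref{Lerr} and \eqref{choice},
$$T_1\La_w(\a)\le(1+5\e)S(\a)+2\le(1+6\e)S(\a)\le(1+8\e)T\La_w(\a).$$
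This contradicts $T_1=(1+9\e)T$, and \eqref{goal2} follows.
\end{proof}

\subsection{Lower bound on the cover time}
\begin{lemma}\label{lower}
If at least $N/2$ vertices have $t(v)\ge T$, then
$$C(U)\ge(1-O(\e))T-O(\e^{-10}\ell).$$
\end{lemma}
The proof occupies the rest of this section. We may assume $T>0$, and we have $T\le\log^2n$ by Lemma \ref{grid}. Choose a set $A$ of at least $N/(2L)$
vertices which have $t(v)\ge T$ and a common value $J\ge1$. We work with $\Pi(T_0)$, where $T_0=(1-10\e)T$.

\medskip\noindent{\bf A change of measure.}
Fix $v\in A$, and let $\a$ attain the minimum in \eqref{tv}. All $\a_j$ are positive.
In what follows, sums and products over $\s$ run over the {\em live} segments of the level $j$ in question. Put
$$Z_0=T_0\La_v(\a),\qquad Z_j=-\sum_\s\log\Gamma_j(\Phi_j(\s))\qquad(1\le j\le J).$$
For a live $j$-segment $\s$, let $\xi_\s=1$ if $\s$ is excused. Otherwise let $\xi_\s$ be the product of $\Psi_{j+1}$ over its
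children if $j<J$, and the indicator that it misses $v$ if $j=J$. Then $\E(\xi_\s\mid\cF_j)=\Gamma_j(\Phi_j(\s))$. Hence
$$M_0=1,\qquad M_1=e^{Z_0-\a_1Z_1},\qquad M_{j+1}=M_j\prod_\s\frac{\xi_\s}{\Gamma_j(\Phi_j(\s))}\quad(1\le j\le J)$$
is a martingale. For $0\le j<J$ we have $M_{j+1}/M_j=e^{Z_j-\a_{j+1}Z_{j+1}}$. Let $\Q$ be the probability measure with density $M_{J+1}$.

Let $\iota$ be the intensity measure of $\Pi(T_0)$. Grouping factors by blocks, we can write $M_j=e^{Z_0}\prod_\omega m_j(\omega)$,
where $m_1,\ldots,m_{J+1}$ is a martingale for a single block $\omega$, and $\int(1-m_j)\,d\iota=Z_0$.
So under $\Q$ the blocks form a Poisson process with intensity $m_{J+1}\,d\iota$, and
\begin{equation}\label{KL}
\E_\Q\log M_j=\int\varphi(m_j)\,d\iota,\qquad\text{where }\varphi(m)=m\log m-m+1\ge0.
\end{equation}
We have $m_1\le1$, and given $\cF_i$, the change of measure multiplies the law of the children of a live $i$-segment by at most $1/\g_i$.
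Induction on $j$ gives, for every $f\ge0$,
\begin{equation}\label{live}
\E_\Q\sum_\s f(\s)\le T_0\|f\|_j\prod_{1\le i<j}\g_i^{-1}.
\end{equation}

\begin{lemma}\label{entropy}
For $1\le j\le J+1$ we have $\E_\Q\log M_j\le(1-10\e)s_j$.
\end{lemma}
\begin{proof}
We have $Z_{i-1}=-\log\E(e^{-\a_iZ_i}\mid\cF_{i-1})$ for $1\le i\le J$, and $Z_i$ does not depend on $\a_1,\ldots,\a_i$.
Write $\partial_j=\partial/\partial\a_j$. Then $\partial_jZ_{j-1}=\E_\Q(Z_j\mid\cF_{j-1})$, and
$\partial_jZ_{i-1}=\a_i\E_\Q(\partial_jZ_i\mid\cF_{i-1})$ for $i<j$. Differentiation is permitted because $Z_i$ and its derivatives are
bounded by a constant times the number of $i$-segments. Thus $\partial_jZ_0=\b_{j-1}\E_\Q Z_j$.

Interpret terms containing $\a_{J+1}$ as zero, and put $S_j=s_{j+1}-s_j+\a_{j+1}S_{j+1}$. Then $S=s_1+\a_1S_1$ and $\partial_jS=\b_{j-1}S_j$.
Let $\theta=T_0/t(v)\le1-10\e$. The function $\theta S-Z_0$ is non-negative on $[0,1]^J$ and vanishes at $\a$. Since all $\a_j>0$,
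$$\E_\Q Z_j\ge\theta S_j,\qquad\text{with equality if }\a_j<1.$$
It follows that
\begin{align*}
\E_\Q\log M_j&=Z_0+\sum_{1\le i<j}(1-\a_i)\E_\Q Z_i-\a_j\E_\Q Z_j\\
&\le\theta\Big(S+\sum_{1\le i<j}(1-\a_i)S_i-\a_jS_j\Big)=\theta s_j.\qedhere
\end{align*}
\end{proof}

Let $b_j=\l_j^{1-8\e}$. Let $\cG_v$ be the event that no block visits $v$, and $M_j\le b_j$ for all $1\le j\le J+1$.

\begin{lemma}\label{barrier}
$\Q(\cG_v)\ge1/\l_1$.
\end{lemma}
\begin{proof}
Let $\cB_j$ be the set of blocks in which a live excused $j$-segment visits $v$. Under $\Q$, every block which visits $v$ lies in some
$\cB_j$. We have $\iota(\cB_j)\le T_0\g_jc_j(v)\le\l_j^{-\d}$. For $j<J$, given $\cF_{j+1}$, the density $m_{J+1}$ depends only on the live
$(j+1)$-segments, while membership of $\cB_j$ depends only on the other $(j+1)$-segments. So for all $j\le J$, the $\Q$-intensity of $\cB_j$ is
$\int_{\cB_j}m_{j+1}\,d\iota$. The inequality $am\le\varphi(m)+e^a$ with $a=\d s_j$, together with \eqref{KL} and Lemma \ref{entropy},
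bounds this by $(s_{j+1}+1)/(\d s_j)\le3/\d$. Hence
\begin{equation}\label{e1}
\Q(\text{no block visits }v)\ge e^{-3L/\d}.
\end{equation}

Write $\log M_j=Z_0+I_j+I'_j$, where $I_j$ is the sum of $\log m_j(\omega)$ over the blocks with $m_j(\omega)>e$, and $I'_j$ is the sum over the rest.
For $m\ge e$ we have $m\log m\le3\varphi(m)$. So $\E_\Q I_j\le3s_j$, and Markov's inequality gives
\begin{equation}\label{e2}
\Q(I_j\le\E_\Q I_j+\e s_j)\ge\e/4.
\end{equation}
For $m\le e$ we have $m\log^2m\le6\varphi(m)$, and for $z\le1$ we have $e^z-1-z\le z^2$. The exponential formula for Poisson sums then gives
$\log\E_\Q e^{a(I'_j-\E_\Q I'_j)}\le6a^2s_j$ for $0\le a\le1$. Taking $a=\e/12$,
\begin{equation}\label{e3}
\Q(I'_j>\E_\Q I'_j+\e s_j)\le e^{-\e^2s_j/24}.
\end{equation}
The events in \eqref{e1} and \eqref{e2} are preserved when blocks are deleted. By the Harris inequality for Poisson processes
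\cite[Theorem 20.4]{LP}, the probability that they all occur is at least the product of their probabilities.
If they all occur and none of the events in \eqref{e3} does, then $\cG_v$ holds, by Lemma \ref{entropy}. So
$$\Q(\cG_v)\ge(\e/4)^Le^{-3L/\d}-Le^{-\e^2s_1/24}\ge e^{-7\ell/\e^4}-Le^{-\ell/(48\e^5)}\ge1/\l_1.\qedhere$$
\end{proof}

\medskip\noindent{\bf The second moment.}
We now show the dependence on $v$ by a superscript. The excused segments are the same for all $v\in A$. Define
$$W_1^v=\min(M_1^v,b_1),\qquad W^v_{j+1}=\min\left(W_j^v\frac{M^v_{j+1}}{M^v_j},\,b_{j+1}\right),\qquad Y_j=\frac1{|A|}\sum_{v\in A}W_j^v.$$
Then $W_j^v\le M_j^v$, with equality on $\cG_v$, and $(Y_j)$ is a non-negative supermartingale.

\begin{lemma}\label{second}
$\E Y_{J+1}^2\le\l_1^2$.
\end{lemma}
\begin{proof}
We have $Y_1\le b_1$ and $\E Y_{j+1}^2\le\E Y_j^2+\E\var(Y_{j+1}\mid\cF_j)$. It suffices to bound the last term by $1/L$, for each $1\le j\le J$.

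For a live $j$-segment $\s$, let $W^{v,\s}$ be $W^v_{j+1}$ with $\xi^v_\s$ replaced by 1, and let $Y^\s$ be its average over $v\in A$.
Given $\cF_j$, the $j$-segments are independent and $Y^\s$ does not depend on $\s$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
\begin{equation}\label{ES}
\E\var(Y_{j+1}\mid\cF_j)\le\E\sum_\s(Y^\s-Y_{j+1})^2.
\end{equation}
Since $0\le\xi^v_\s\le1$,
\begin{equation}\label{d1}
0\le W^{v,\s}-W_{j+1}^v\le W^{v,\s}(1-\xi_\s^v)\le b_{j+1}(1-\xi^v_\s).
\end{equation}
By independence and \eqref{dom},
\begin{equation}\label{d2}
\E\big(W^{v,\s}(1-\xi^v_\s)\mid\cF_j\big)\le W_j^v\,\frac{1-\Gamma_j(\Phi^v_j(\s))}{\Gamma_j(\Phi^v_j(\s))}\le\frac{M_j^v\,p_j^v(\s)}{\g_j}.
\end{equation}

Let $R_\s$ be the number of vertices of $A$ visited by $\s$. By \eqref{dom}, $\sum_{v\in A}(1-\xi_\s^v)\le\E(R_\s\mid\cF_{j+1})$.
For a $j$-segment started at any vertex $x$, \eqref{cap} gives
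$$\E R_\s=\sum_{v\in A}K_j(x,v)\frac{Nc_j(v)}{\l_j}\le r:=N\l_j^{\d-1}.$$
Here $r\ge1$, because $\l_j/N\le c_j(v)\le\l_j^\d$. The length of the segment is exponential, so the strong Markov property gives
$\Pr(R_\s\ge i\lceil2r\rceil)\le2^{-i}$ for all $i$. Hence $\E e^{R_\s/(6r)}\le10$.

Call $\s$ {\em wide} if $\E(R_\s\mid\cF_{j+1})>r\l_j^\d$. By Jensen's inequality, the expected number of wide $j$-segments is at most
$10T_0\l_j\exp(-\l_j^\d/6)$. Each contributes at most $b_{j+1}^2\le n^4$ to \eqref{ES}, so by \eqref{par} their total contribution is at most $1/n$.
If $\s$ is not wide, then \eqref{d1} gives
$$Y^\s-Y_{j+1}\le b_{j+1}\,r\l_j^\d/|A|\le\l_j^{1-6\e}\l_j^{3\d-1}=\l_j^{3\d-6\e}.$$
Use this for one factor of the square in \eqref{ES}, and use \eqref{d1} and \eqref{d2} for the other. By \eqref{live} and \eqref{par},
$$\E\var(Y_{j+1}\mid\cF_j)\le\frac1n+\frac{\l_j^{3\d-6\e}}{\g_j}\max_{v\in A}\E_{\Q^v}\sum_\s p_j^v(\s)
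\le\frac1n+T_0\l_j^{4\d+4\e^2-6\e}\le\frac1L.\qedhere$$
\end{proof}

Let $\cE_0$ be the event that $\Pi(T_0)$ fails to cover $U$. By Lemma \ref{barrier},
$$\E(Y_{J+1}1_{\cE_0})\ge\frac1{|A|}\sum_{v\in A}\E(M_{J+1}^v1_{\cG_v})\ge\frac1{\l_1}.$$
The Cauchy--Schwarz inequality and Lemma \ref{second} give $\Pr(\cE_0)\ge\l_1^{-4}$. Lemma \ref{lower} now follows from Lemma \ref{link}(b).
\hfill$\Box$

\section{The cover time of $D$: removing Assumption 1}\label{remove}
Let $\pi$ be the stationary distribution of the walk on $D$. Give the steps independent exponential durations of mean 1.
This changes no expected hitting or cover time. For a set $U\subseteq V$ of size $N\ge1$, introduce a clock which runs at speed
$1/(2H_DN\pi_x)$ while the walk is at $x\in U$, and which stops while the walk is outside $U$.
Timed by this clock, the walk is a chain on $U$ with uniform stationary distribution. Its generator is
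\begin{equation}\label{gen}
\cL(x,y)=2H_DN\pi_x\big(P_U(x,y)-1_{x=y}\big),
\end{equation}
where $P_U(x,y)$ is the probability that the walk from $x$ first returns to $U$ at $y$.

By \eqref{occ}, a stopping time $\tau$ which returns the walk to its starting vertex has mean $\E\tau/(2H_D)$ on the new clock.
Applying this to a round trip between two vertices of $U$, we see that the new chain satisfies Assumption 1.
Next, for $A\subseteq U$, let $C_U(A)$ be the cover time of $A$ in the new chain. In any chain, the mean time to cover $A$ and then return to
the start differs from the cover time of $A$ by at most the maximum hitting time. So
\begin{equation}\label{clock}
C(A)=2H_DC_U(A)+O(H_D).
\end{equation}
Compute the values $t(v)$, $v\in U$, for the chain \eqref{gen}. We define $\Theta_\e(U)$ to be $2H_D$ times the $\lceil N/2\rceil$-th smallest of them.

\begin{proof}[Proof of Theorem \ref{thform}]
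By Lemma \ref{lower} and \eqref{clock}, for every $U$,
\begin{equation}\label{fin1}
C_D\ge C(U)\ge(1-O(\e))\Theta_\e(U)-O(\e^{-10}h_D).
\end{equation}
For the other direction put $U_0=V$. Given $U_i\ne\emptyset$, form the chain \eqref{gen} on $U_i$. Let $A_i$ be the set of its good vertices
whose value is at most the median, and put $U_{i+1}=U_i\setminus A_i$. By Lemma \ref{lemgood}, $|A_i|\ge|U_i|/4$. So $V$ is partitioned into
$O(\log n)$ sets $A_i$. By Lemma \ref{upper} and \eqref{clock},
$$C(A_i)\le(1+O(\e))\Theta_\e(U_i)+O(\e^{-10}h_D).$$
Now $\tau_V=\max_i\tau_{A_i}$. By Lemma \ref{conc}, it exceeds $(1+\e)\max_iC(A_i)+\kappa aH_D/\e$ with probability $O(e^{-a}\log n)$.
Integrating over $a$, we obtain
\begin{equation}\label{fin2}
C_D\le(1+O(\e))\max_i\Theta_\e(U_i)+O(\e^{-10}h_D).
\end{equation}
The theorem follows from \eqref{fin1} and \eqref{fin2}.
\end{proof}

\section{Computing the cover time}\label{algs}
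\subsection{Proof of Theorem \ref{thalg}}
Fix an admissible $\e$ and a set $U$. The quantities $\pi$, $H_D$, $P_U$ and $K_0,\ldots,K_{L+1}$ are found exactly by linear algebra,
since each $\l_j$ involved has $(\log n)^{O(1)}$ bits. As $1/\e$ is an integer, we can also find $J(v)$ and test \eqref{good} exactly.

The number of grid points is at most $(q+1)^L=e^{O(\ell^2/\e)}=n^{o(1)}$. At each of them we evaluate \eqref{rec} by means of \eqref{Rj},
computing the entries of each $\Psi_j$ as rationals in $[0,1]$ with error at most $n^{-10}$. By \eqref{lip} and \eqref{par}, the resulting error
in $\La_v$ is at most $n^{-10}\sum_{j\le J}\l_j^{1+4\e^2}\le n^{-6}$. In view of Lemma \ref{grid}, we obtain in polynomial time numbers
$\tilde t(v)$ with $t(v)\le\tilde t(v)\le(1+O(\e))t(v)$.

Construct the sets $U_i$ of Section \ref{remove} using $\tilde t$ in place of $t$. Let $\wh\Theta_\e$ be $2H_D$ times the largest
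median of $\tilde t$ that arises. The proofs of \eqref{fin1} and \eqref{fin2} apply to $\wh\Theta_\e$. So for a suitable absolute constant $\kappa_1$, the number
$B_\e=(1+\kappa_1\e)\wh\Theta_\e+\kappa_1\e^{-10}\ell H_D$ satisfies
$$C_D\le B_\e\le C_D+O(\e C_D+\e^{-10}h_D).$$
The algorithm returns the smallest of $\lceil1+\log n\rceil H_D$ and the numbers $B_\e$ for admissible $\e$.

For bounded $n$ the first of these suffices. For large $n$ let $\e_*=(h_D/C_D)^{1/11}$. By \eqref{mat}, $\e_*\ge(\log n)^{-1/10}$.
If $\e_*\le\e_0/2$, there is an admissible $\e\in[\e_*,2\e_*]$, and it gives error $O(C_D^{10/11}h_D^{1/11})$.
Otherwise $C_D=O(h_D)$, and the largest admissible $\e$ gives error $O(h_D)$.
\hfill$\Box$

\subsection{Proof of Theorem \ref{thq}}
We first reduce to a walk of polynomial length. Run the walk from $x$ in continuous time, as in Section \ref{remove}.
Let $\l=n^2/(\e H_D)$, and produce marks at rate $\l(1+1/(n\pi_y))$ while the walk is at $y$. Let $Y_0=x$, and let $Y_1,Y_2,\ldots$ be the
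positions at the marks. This is a Markov chain. Its matrix can be computed exactly, and so can the mean time $g(y)\le1/\l$ from $y$ to the next mark.

By \eqref{occ}, the mean time from a visit to $v$ until the next mark at $v$ is at most $n/\l$. Let $\tau'$ be the time of the mark at which the
sequence $Y$ covers $V$. Then $0\le\E\tau'-\E\tau_V\le n^2/\l=\e H_D$, and
\begin{equation}\label{sum}
\E\tau'=\sum_{t\ge0}\sum_yg(y)\,\Pr\big(Y_t=y,\ \{Y_0,\ldots,Y_t\}\ne V\big).
\end{equation}
The mean rate of marks is $2\l$. Applying \eqref{occ} to a round trip, the hitting times of $Y$ are at most $2\l(2H_D+2n/\l)\le8n^2/\e$.
So there is a power of two $M=(n/\e)^{O(1)}$ such that the terms with $t\ge M$ contribute at most $1/\l$ to \eqref{sum}.
If we estimate each remaining probability to within $1/(nM)$, then we know $\E_x\tau_V$ to within $O(\e H_D)=O(\e C_D)$.

Generate $Y_0,\ldots,Y_M$ by bisection. First sample $Y_M$, and then sample the midpoint of each dyadic interval given its two ends.
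Use $O(\log(n/\e))$ fresh random bits for each sample, enough to make the total variation error of the whole path at most $1/(2nM)$.
Each $Y_t$ depends on only $O(\log M)$ samples, and so on $O(\log^2(n/\e))$ bits. Writing each event $\{Y_t=y\}$ in disjunctive normal form,
we can express each event in \eqref{sum} by a circuit of bounded depth and size $\exp\{O(\log^2(n/\e))\}$.

Nisan's generator \cite{Nis} estimates the acceptance probability of a bounded depth circuit of size at most $s$ to within $1/s$, in deterministic time
$\exp\{(\log s)^{O(1)}\}$. We apply it to these circuits, take the maximum over $x$, and rescale $\e$ by a constant.
\hfill$\Box$

\end{document}
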